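\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{\normalfont\scshape Theorem}[section]
\newtheorem*{main}{\normalfont\scshape Main Theorem}
\newtheorem{prop}[thm]{\normalfont\scshape Proposition}
\newtheorem{lem}[thm]{\normalfont\scshape Lemma}
\newtheorem{cor}[thm]{\normalfont\scshape Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\normalfont\scshape Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ttt}{\mathfrak{t}}
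\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Zeta functions of prehomogeneous spaces as Fock space characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Igusa zeta function, Bernstein--Sato polynomial, prehomogeneous vector space, shuffle algebra}

\begin{abstract}
We prove Igusa's strong monodromy conjecture for the relative invariants of every reductive prehomogeneous vector space whose generic stabilizer is connected and reductive with simply connected derived group.
The zeta function and the Bernstein--Sato polynomial are both products over the same set of fundamental invariants of the group.
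The proof uses shuffle-type operators to identify the homology of contact loci with a bosonic Fock space.
For multiples of real Schur roots of any acyclic quiver, we also compute both products in terms of roots.
\end{abstract}
\maketitle

\section{Introduction}

A polynomial $f$ over a number field $F$ has two classical invariants that measure its singularities (cf.\ \cite{Den,IgBook}):
\begin{enumerate}
\item for each finite place $v$, with ring of integers $\OO_v$ and residue field of size $q$, the \textit{Igusa zeta function}
\[Z_v(f,s)=\int_{\OO_v\times\cdots\times\OO_v}|f(x)|_v^s\,dx,\]
which is a rational function of $q^{-s}$;
\item the \textit{Bernstein--Sato polynomial} $b_f(s)$, the monic polynomial of least degree such that $Pf^{s+1}=b_f(s)f^s$ for some polynomial differential operator $P$ depending polynomially on $s$.
\end{enumerate}
The first counts solutions of congruences and the second comes from differential equations.
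Igusa's \textit{strong monodromy conjecture} nevertheless predicts that, for almost all $v$, the real part of every pole of $Z_v(f,s)$ is a root of $b_f(s)$.

The conjecture grew out of computations for relative invariants of \textit{prehomogeneous vector spaces}, which are representations with an open orbit.
For the $n\times n$ determinant, one has
\[Z_v(\det,s)=\prod_{d=1}^n\frac{1-q^{-d}}{1-q^{-d-s}},\qquad b_{\det}(s)=\prod_{d=1}^n(s+d).\]
Igusa \cite{Ig84} found the same pattern for the irreducible regular spaces whose open orbit remains a single orbit over $p$-adic fields.
Kimura, Sato and Zhu \cite{KSZ} proved the conjecture for the reduced irreducible regular spaces.
Both results rest on the classification of irreducible spaces.
Certain classified families of reducible spaces were later computed one at a time; see for example \cite{Wak}.

General reducible spaces have no such classification, and they often have infinitely many orbits.
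Quivers already supply many examples, among them the linear free divisors of Buchweitz and Mond \cite{BM}.
For quivers, $b_f$ was computed in type $A$ by Sugiyama \cite{Sug}.
L\H{o}rincz \cite{Lor} treated the cases reachable by reflection functors, which include all Dynkin quivers.
We know of no earlier result that covers all real Schur roots of wild quivers.
Here we prove the conjecture under a hypothesis on the generic stabilizer alone.

\subsection{Statement of the main theorem}
Let $G$ be a connected reductive complex group and let $V\neq0$ be a representation with an open orbit $\Omega=G\cdot v_0\cong G/H$.
Throughout, we assume:
\begin{equation}\label{Hyp}
\textit{$H$ is connected and reductive, and its derived group $H'$ is simply connected.}
\end{equation}
The \textit{degrees} of a reductive group are those of the fundamental invariants of its Weyl group, so $GL_n$ has degrees $1,\ldots,n$.
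We will see that the degrees of $H$ form a sub-multiset of the degrees of $G$.
Let $d_1,\ldots,d_R$ be the remaining degrees.
Let $F$ be any number field over which $G$ is split and over which $V$ and the components of $V\setminus\Omega$ are defined.

\begin{main}
Assume \eqref{Hyp} and let $f$ be a nonzero relatively invariant polynomial on $V$, defined over $F$.
There are integers $N_1,\ldots,N_R\ge0$, additive under products of relative invariants, such that
\[
Z_v(f,s)=\prod_{k=1}^R\frac{1-q^{-d_k}}{1-q^{-d_k-N_ks}}\quad\hbox{for almost all }v,
\qquad
b_f(s)=\prod_{k=1}^R\,\prod_{j=0}^{N_k-1}\left(s+\frac{d_k+j}{N_k}\right).
\]
In particular, the real part of a pole of order $e$ of $Z_v(f,s)$ is a root of $b_f(s)$ of multiplicity at least $e$.
\end{main}

\noindent The space $V$ may be reducible and may have infinitely many orbits.
The hypothesis holds for every multiple $n\beta$ of a real Schur root of an acyclic quiver, where $H=GL_n$.
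In that case, Theorem \ref{QuiverThm} lists the pairs $(N_k,d_k)$ in terms of the inversions of the reflection in $\beta$.

\subsection{Strategy of the proof}
The product for $Z_v(f,s)$ looks like the character of a bosonic Fock space, and we prove that it is one.
The method has a parallel in Wen's work on wreath Macdonald polynomials \cite{Wen}.
There, a geometrically defined module is compared with a bosonic Fock space through Heisenberg operators that cannot be written down directly.
Wen realizes these operators as shuffle elements, that is, as symmetrized rational functions.
He then locates them by means of a filtration, the Gordon filtration adapted from Feigin and Tsymbaliuk \cite{FT}.
We work in a different setting and do not need the results of \cite{Wen}.

Our filtration lives on the ring $\Lambda$ of Weyl group invariants.
We view $\Lambda$ as the equivariant cohomology of the space of arcs in $V$, and we let $\FF^a$ consist of the classes supported where $f$ vanishes to order at least $a$.
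A purity theorem shows that the zeta function is essentially the character of $\gr\Lambda$.
Purity is reduced to Hessenberg varieties, as in the work of Goresky, Kottwitz and MacPherson \cite{GKM}.

Hecke modifications of arcs give difference operators of shuffle type that shift the filtration.
They are the convolution operators of the Coulomb branch of Braverman, Finkelberg and Nakajima \cite{BFN}; see \cite{HKW} for related modules.
The central step is to find among them $R$ raising and $R$ lowering operators that are paired nondegenerately.
We never compute these operators.
Their existence follows from an extremal argument modeled on the Kostant--Rosenlicht theorem that unipotent orbits are closed.
They force $\gr\Lambda$ to be a polynomial ring.

To reach $b_f$, we multiply the local zeta functions over all places and apply Poisson summation as in Sato and Shintani \cite{SS}.
The functional equation of the Dedekind zeta function then determines the archimedean factor.
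The idea of recovering archimedean data from Igusa zeta functions in this way is due to Kimura \cite{Ki94}.

\subsection{Further directions}
We treat the conjecture in the form stated above.
We do not address its variants with ramified characters or general test functions.
Some hypothesis on $H$ is necessary for our product formula, which fails for a nondegenerate ternary quadratic form.
It would be interesting to describe $\gr\Lambda$ when $H$ is disconnected.
The products over roots in Section \ref{Quivers} also resemble those for vertex functions of zero-dimensional quiver varieties \cite{DS,DKL}, and we expect a direct relation.

\subsection{Outline of the paper}
Section \ref{PV} collects facts on prehomogeneous spaces and the affine Grassmannian.
Section \ref{Contact} proves purity and defines the filtration.
Section \ref{Shuffle} constructs the operators and the Fock space structure.
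Section \ref{Zeta} deduces the Main Theorem, and Section \ref{Quivers} treats quivers.

\subsection{Notation}
We set $\NN=\ZZ_{\ge0}$, $\OO=\CC[[z]]$ and $\KK=\CC((z))$.
Fix a maximal torus $T\subset G$ with Lie algebra $\ttt$ and Weyl group $W$.
Cohomology has complex coefficients unless stated otherwise.
We grade $\Lambda=H^*_G(\mathrm{pt})=\CC[\ttt]^W$ by polynomial degree, and $\Hilb$ denotes the Hilbert series in the variable $t$.
Finally, $(x)_N=x(x+1)\cdots(x+N-1)$.

\section{Prehomogeneous spaces}\label{PV}
For the general theory we refer to \cite{KiBook}.

\subsection{Relative invariants}\label{RelInv}
Since $H$ is reductive, $\Omega$ is affine.
Its complement is therefore a union of irreducible hypersurfaces $\{f_i=0\}$, $1\le i\le p$, and $f_i(gv)=\chi_i(g)f_i(v)$ for characters $\chi_i$.
Up to scalars, the relatively invariant polynomials are the monomials $\mathbf f^m=\prod_if_i^{m_i}$ with $m\in\NN^p$.

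A Hermitian form invariant under a maximal compact subgroup identifies $V$ antilinearly with $V^*$, up to the Cartan involution of $G$.
Thus $V^*$ also satisfies \eqref{Hyp}.
We write $\Omega^*$ for its open orbit and $f_i^*$ for the conjugate of $f_i$, which has character $\chi_i^{-1}$.
By a theorem of Sato, there are nonzero polynomials $B_m(s)$ in $s\in\CC^p$ with
\begin{equation}\label{Sato}
(\mathbf f^*)^m(\partial)\,\mathbf f^{s+m}=B_m(s)\,\mathbf f^s.
\end{equation}
They have real coefficients, since their values on $\NN^p$ are ratios of squared norms.
By \cite[Corollary 2.5.10]{Gy}, the restriction of $B_m$ to the line through $m$ is the Bernstein--Sato polynomial:
\begin{equation}\label{Gyoja}
b_{\mathbf f^m}(s)=\mathrm{const}\cdot B_m(sm)\qquad(s\in\CC).
\end{equation}

\subsection{Symmetric polynomials}

\begin{lem}\label{Onto}
The restriction $\Lambda\to H^*_H(\mathrm{pt})$ is surjective, and every character of $H$ extends to $G$.
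\end{lem}

\begin{proof}
Restriction from $V$ to its open subset $\Omega$ is surjective on equivariant Chow groups.
These are the Chow groups of $BG$ and $BH$.
In codimension one they are the character groups, and after tensoring with $\CC$ they are the cohomology rings.
\end{proof}

Let $I\subset\Lambda$ be the kernel.
Both $\Lambda$ and $\Lambda/I$ are graded polynomial rings, so we may choose homogeneous generators with
\[\Lambda=\CC[h_1,\ldots,h_\ell],\qquad I=(h_1,\ldots,h_R),\qquad \deg h_k=d_k.\]

\subsection{Changing the group}\label{Change}
We may replace $G$ by $G\times\CC^\times$, where the second factor acts by scalars.
The new stabilizer is an extension of $\CC^\times$ by $H$, so \eqref{Hyp} and $d_1,\ldots,d_R$ are unaffected.
From now on, \textit{$G$ contains the scalars}.

We will also use a smaller group.
Extend a basis of the character group of $H$ to characters of $G$, and let $G'$ be their common kernel.
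Then $G=G'H$ and $G'\cap H=H'$.
Hence $\Omega=G'/H'$, and $G'$ is connected and reductive.
By Steinberg's theorem $H^1(\KK,H')=1$ (cf.\ \cite[III.2]{Serre}) and Hensel's lemma,
\begin{equation}\label{Transitive}
\Omega(\KK)=G'(\KK)v_0,\qquad\Omega(\OO)=G'(\OO)v_0.
\end{equation}

\subsection{The affine Grassmannian}\label{Grass}
Let $\Gr=G(\KK)/G(\OO)$, with $\CC^\times$ acting by loop rotation and equivariant parameter $\eps$.
Its $T$-fixed points are the $z^\lambda$ for cocharacters $\lambda$, and $\Gr_{G'}$ is a union of its components.
We call a finite union of closures of $G(\OO)$-orbits a \textit{bounded} subvariety.

Each $h\in\Lambda$ gives two classes in $H^*_{G\times\CC^\times}(\Gr)$.
One is pulled back from a point and is still called $h$.
The other is the characteristic class $h'$ of the tautological $G$-bundle.
We fix the sign of $\eps$ so that $h'$ restricts to $h(x+\eps\lambda)$ at $z^\lambda$.
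The difference is divisible by $\eps$, and we set
\[\tau(h)=(h'-h)/\eps.\]
We need three properties of the image of $\tau(h)$ in ordinary cohomology:
\begin{enumerate}
\item if $\deg h=1$, then $\tau(h)$ is the locally constant function with value $h(\lambda)$ at $z^\lambda$;
\item the $\tau(h_k)$ with $\deg h_k\ge2$ freely generate the cohomology of each component;
\item if $\deg h\ge2$, then $\tau(h)$ is invariant under translation by $G(\KK)$.
\end{enumerate}
The second goes back to Bott; see \cite[Theorem 1]{BF} for this form.
For the third, it is enough to translate by some $z^\mu$.
In $T$-equivariant cohomology this adds $\partial_\mu h$, which is a class of positive degree pulled back from a point.

\section{Contact loci}\label{Contact}
In this section and the next, we fix $f=\mathbf f^m$ with all $m_i>0$, so that $\Omega=\{f\ne0\}$.
Let $\chi$ be its character.

\subsection{Cylinders}
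Put $V_k=V(\OO/z^k)$.
For a variety $Y$, a \textit{cylinder} $X\subset Y\times V(\OO)$ is the preimage of a locally closed subset $X_k\subset Y\times V_k$.
The Borel--Moore homology
\[\HH^i(X):=H^{BM}_{2\dim V_k-i}(X_k)\]
does not depend on the level $k$, and neither do its equivariant versions.
We often identify $X$ with $X_k$.
The main examples are
\[C_b=\{v:\ord f(v)=b\},\qquad Z_a=\{v:\ord f(v)\ge a\},\qquad U_a=V(\OO)\setminus Z_a.\]

We say that homology is \textit{pure} if each $H^{BM}_j$ has weight $-j$, which is the lowest weight possible.
For a smooth variety, this means that each $H^i$ has weight $i$.
We use two standard consequences of \cite{Del}, which hold equivariantly as well.
First, a variety with a finite stratification by pure strata is pure.
Second, pushforward along a proper surjection and restriction to an open subset are both surjective on lowest weight parts.

\subsection{Hecke modifications}
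The \textit{weight} of $g\in\Gr$ is $\ord\chi(g)$, which is locally constant.
If $g$ has weight $w$, then
\begin{equation}\label{Order}
\ord f(g^{-1}v)=\ord f(v)-w.
\end{equation}
For bounded $Y$, consider the closed cylinder
\[\RR_Y=\{(g,v)\in Y\times V(\OO):g^{-1}v\in V(\OO)\}\]
and its proper projection $\Pi$ to $V(\OO)$.
Over each $G(\OO)$-orbit, $\RR_Y$ is a vector bundle.
Its equivariant homology is therefore even, and $G$-equivariant classes lift to $(G\times\CC^\times)$-equivariant ones.

\begin{lem}\label{Cover}
For each $b$, we have $C_b\subset\Pi(\RR_Y)$ for some bounded $Y\subset\Gr_{G'}$ of weight $b$.
Each $Z_a$ is a finite union of sets $\Pi(\RR_Y)$ with $Y$ of weight at least $a$.
\end{lem}

\begin{proof}
By \eqref{Transitive}, $C_b$ is covered by countably many cylinders $\Pi(\RR_Y)$ with $Y\subset\Gr_{G'}$ of weight $b$.
Such a cover has a finite subcover \cite[Lemma 2.4]{DL}.
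Next, each irreducible component of $Z_a$ contains arcs with $f(v)\neq0$.
It thus has a dense open subset inside some $C_b$ with $b\ge a$, and so it lies in the corresponding closed set $\Pi(\RR_Y)$.
Conversely, $\Pi(\RR_Y)\subset Z_a$ by \eqref{Order}.
\end{proof}

\subsection{Purity}

\begin{prop}\label{Purity}
The cohomology $H^*_G(U_a)$ is pure for every $a$.
\end{prop}

The proof occupies the rest of this subsection.
We cover $C_b$ by a space that is visibly pure and then descend.

\subsubsection{A transverse torus}
The zero set of $I$ in $\ttt$ has codimension $R$.
Choose a subtorus $S\subset T$ of dimension $R$ whose Lie algebra meets this set only at $0$.
An element of $\ttt$ that fixes a point of $\Omega$ is conjugate into $\mathrm{Lie}\,H$, so $I$ vanishes on it.
Thus $S$ acts on $\Omega$ with finite stabilizers.
The same holds on $C_b$, because a polynomial representative of a jet in $C_b$ has generic value in $\Omega$.

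We have $H^*_T(\Omega)=\CC[\ttt]/(h_1,\ldots,h_R)$.
The linear equations of $\mathrm{Lie}\,S$ form a regular sequence in this ring.
By the Gysin sequences, $H_S^*(\Omega)$ is a quotient of $H^*_T(\Omega)$ and hence is pure.

It suffices to prove that each $\HH_S^*(C_b)$ is pure.
Indeed, $H^*_S(U_a)$ is then pure by stratification.
So is $H_T^*(U_a)$, by the Leray spectral sequence over $B(T/S)$, and $H^*_G(U_a)$ is a summand of the latter.

\subsubsection{The cover}
Let
\[\YY=\{(g,v)\in\Gr_{G'}\times C_b:g^{-1}v\in\Omega(\OO)\}.\]
By \eqref{Order}, this is the union of the closed subsets $\RR_Y|_{C_b}$ over bounded $Y\subset\Gr_{G'}$ of weight $b$.
We define $\HH_S^*(\YY)$ as the colimit over $Y$.

\begin{lem}\label{CoverPure}
$\HH_S^*(\YY)$ is pure.
\end{lem}

\begin{proof}
Stratify $\YY$ by the $G(\OO)$-orbits $\Gr_\lambda$.
Let $V^+$ be the sum of the nonnegative weight spaces of $\lambda$ in $V$.
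Let $P$ be the parabolic subgroup defined in the same way, and let $L$ be the centralizer of $\lambda$.
The fiber $X$ of $\YY$ over $z^\lambda$ is a vector bundle over $\Omega\cap V^+$, through the map $v\mapsto(z^{-\lambda}v)|_{z=0}$.
In particular, the stratum $\YY_\lambda$ is smooth.
The maps
\[\YY_\lambda\longleftarrow G\times_LX\longrightarrow G\times_P(\Omega\cap V^+)\]
are $G$-equivariant homotopy equivalences.
The space on the right is smooth and projective over $\Omega=G/H$.
Since $H$ is connected and $H^*_S(\Omega)$ is pure, its $S$-equivariant cohomology is pure.
\end{proof}

\subsubsection{Descent}
The following lemma completes the proof of Proposition \ref{Purity}.

\begin{lem}
The map $\Pi_*:\HH_S^*(\YY)\to\HH_S^*(C_b)$ is surjective.
\end{lem}

\begin{proof}
By \eqref{Transitive}, the fiber of $\YY$ over $g_0v_0$, with $g_0\in G'(\KK)$, is $g_0\Gr_{H'}$.
It is connected because $H'$ is simply connected.
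By Lemma \ref{Onto}, there are homogeneous $\eta_1,\ldots,\eta_c\in\Lambda$ that restrict to free generators of $H^*_{H'}(\mathrm{pt})$.
By \ref{Grass}, the monomials $\tau^J$ in $\tau(\eta_1),\ldots,\tau(\eta_c)$ restrict to a basis of the cohomology of each fiber.

Fix $Y_0$ as in the first part of Lemma \ref{Cover} and a level $k_0>b$ at which $\RR_{Y_0}$ is defined.
For an $S$-stable locally closed subset $C\subset C_b$ of level $k_0$, define
\[\Theta_C:\HH_S^i(\YY|_C)\to\bigoplus_J\HH_S^{i+\deg\tau^J}(C),\qquad\kappa\mapsto\big(\Pi_*(\tau^J\cap\kappa)\big)_J,\]
where $\deg\tau^J$ is the cohomological degree.
Only finitely many summands are nonzero, since $S$ has finite stabilizers.
We claim that $\Theta_C$ is an isomorphism.
The lemma is then the statement for the component $J=0$.

The maps $\Theta_C$ respect the long exact sequences of closed subsets.
By the five lemma and Noetherian induction, we may shrink $C$ to any nonempty $S$-stable open subset.
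We may also pass to a finite \'etale $S$-equivariant cover, because the transfer makes $\Theta_C$ a retract of the corresponding map upstairs.
Since $\RR_{Y_0}$ surjects onto $C$, we may thus replace $C$ by $S\times\tilde C$, where $\tilde C$ carries a section of $\RR_{Y_0}$.
After shrinking again, the section lifts to a map $\tilde g:\tilde C\to G'(\KK)$.
We are reduced to ordinary homology over $\tilde C$.

The translates $\tilde gY$ of bounded subvarieties give a cofinal exhaustion of $\YY|_{\tilde C}$.
Now $\tilde g^{-1}v\in\Omega(\OO)$, and $G'(\OO/z^k)\to\Omega(\OO/z^k)$ has \'etale local sections.
At a high enough level, the term indexed by $Y$ is therefore a locally trivial bundle with fiber $Y\cap\Gr_{H'}$.
This fiber is a finite union of Schubert cells of $\Gr_{H'}$.
Its cohomology is a quotient of $H^*(\Gr_{H'})$, and the two agree in a range of degrees that grows with $Y$.
For fixed $i$ and large $Y$, the Leray--Hirsch theorem shows that $\Theta$ is an isomorphism on this term.
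The claim follows by passing to the colimit.
\end{proof}

\subsection{The filtration}

\begin{defn}
For $a\in\ZZ$, let
\[\FF^a=\ker\big(\Lambda\to H^*_G(U_a)\big),\qquad\FF_\eps^a=\ker\big(\Lambda[\eps]\to H^*_{G\times\CC^\times}(U_a)\big).\]
\end{defn}

\noindent Thus $\FF^a$ is the image of $\HH^*_G(Z_a)$.
We have $\FF^a=\Lambda$ for $a\le0$ and $\FF^1=I$.

\begin{cor}\label{Saturated}
We have $H^*_G(U_a)=\Lambda/\FF^a$.
The quotient $\Lambda[\eps]/\FF_\eps^a$ is free over $\CC[\eps]$, and setting $\eps=0$ maps $\FF^a_\eps$ onto $\FF^a$.
\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{Purity}, since restriction is surjective on lowest weight parts.
In particular, $H^*_G(U_a)$ is even.
The spectral sequence over $B\CC^\times$ then degenerates, which gives the rest.
\end{proof}

\section{Shuffle operators}\label{Shuffle}
We now construct operators that shift the filtration and extract from them a system of bosons.

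\subsection{Difference operators}

\begin{defn}
For $w\in\ZZ$, let $\DD_w$ be the set of finite sums
\[D=\sum_{\langle\chi,\lambda\rangle=w}c_\lambda(x,\eps)\,e^{\eps\partial_\lambda}\]
satisfying the following conditions:
\begin{enumerate}
\item the $c_\lambda$ are homogeneous rational functions of a common degree with no pole along $\eps=0$;
\item $D(\FF_\eps^a)\subset\FF_\eps^{a+w}$ for all $a\in\ZZ$.
\end{enumerate}
\end{defn}

\noindent In particular, $D$ preserves $\Lambda[\eps]$.
Multiplication by a homogeneous element of $\Lambda$ lies in $\DD_0$.
For bounded $Y$ of weight $w$ and homogeneous $\kappa\in\HH^*_{G\times\CC^\times}(\RR_Y)$, define
\[\Xi_\kappa(h)=\Pi_*(h'\cap\kappa),\qquad h\in\Lambda[\eps].\]
For example, let $Y=\Gr_\lambda$ with $\lambda$ minuscule.
Then $\kappa$ is given by a $W_\lambda$-invariant polynomial, and up to sign $\Xi_\kappa(h)$ is the shuffle expression
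\[\sum_{W/W_\lambda}\kappa\cdot\frac{\prod_\omega\prod_{0\le j<\langle\omega,\lambda\rangle}(\omega+j\eps)}{\prod_{\langle\alpha,\lambda\rangle>0}\alpha}\,h(x+\eps\lambda),\]
where $\omega$ runs over the weights of $V$ and $\alpha$ over the roots.

\begin{lem}\label{Generate}
We have $\Xi_\kappa\in\DD_w$.
For $a\ge1$, the space $\FF^a$ is spanned by the elements $\Xi_\kappa(1)|_{\eps=0}$ with $w\ge a$.
\end{lem}

\begin{proof}
Since $T$ contains the scalars, the $T$-fixed points of $\RR_Y$ are the points $(z^\lambda,0)$.
Localization to them only inverts characters of $T\times\CC^\times$ that are nontrivial on $T$.
This writes $\Xi_\kappa$ as a difference operator satisfying (1).

Over $U_{a+w}$, we have $\ord f(g^{-1}v)<a$ by \eqref{Order}.
For $a\le0$, this part of $\RR_Y$ is empty.
For $a>0$, the assignment $(g,v)\mapsto g^{-1}v$ maps it to the quotient stack of $U_a$ by $G(\OO/z^a)\rtimes\CC^\times$, and $h'$ is the pullback of $h$.
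Thus $h'$ vanishes over $U_{a+w}$ whenever $h\in\FF^a_\eps$.
This proves (2).

Finally, $\Lambda$ is pure, so $\FF^a$ is the image of the lowest weight part of $\HH^*_G(Z_a)$.
By Lemma \ref{Cover}, this part is spanned by pushforwards from the $\RR_Y$ of weight at least $a$.
\end{proof}

\subsection{Symbols}
Introduce variables $y_1,\ldots,y_\ell$ conjugate to $h_1,\ldots,h_\ell$, with Poisson bracket
\[\{\phi,\psi\}=\sum_{j=1}^\ell\left(\frac{\partial\phi}{\partial y_j}\frac{\partial\psi}{\partial h_j}-\frac{\partial\phi}{\partial h_j}\frac{\partial\psi}{\partial y_j}\right).\]
The \textit{symbol} of $D\in\DD_w$ is
\[[D]=\sum_\lambda c_\lambda(x,0)\exp\Big(\sum_jy_j\,\partial_\lambda h_j\Big).\]
It is the value at $\eps=0$ of $e^{-y\cdot h/\eps}D(e^{y\cdot h/\eps})$.
The coefficients of this series in $y$ lie in $\Lambda[\eps^{\pm1}]$ and have no pole along $\eps=0$, so $[D]\in\Lambda[[y]]$.
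Let $\Aa_w$ be the set of symbols of elements of $\DD_w$, and let $\ev:\Lambda[[y]]\to\Lambda$ set $y=0$.

\begin{lem}\label{Symbols}
The following hold:
\begin{enumerate}
\item $\Aa_w\Aa_{w'}\subset\Aa_{w+w'}$ and $\{\Aa_w,\Aa_{w'}\}\subset\Aa_{w+w'}$;
\item $\ev(\Aa_w)\subset\FF^w$, and for $a\ge1$ the sets $\ev(\Aa_w)$ with $w\ge a$ span $\FF^a$;
\item $\Aa_w\subset I[[y]]$ for $w>0$;
\item viewing $\chi$ as a linear function on $\ttt$, we have $\chi\in I$ and $\{\phi,\chi\}=w\phi$ for $\phi\in\Aa_w$;
\item as $\phi$ runs over all symbols, the vectors $(\partial\phi/\partial y_j)_j$ at $h=y=0$ span $\CC^\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
For $D\in\DD_w$ and $D'\in\DD_{w'}$, the operator $\eps^{-1}(DD'-D'D)$ has no pole along $\eps=0$.
It lies in $\DD_{w+w'}$ by the freeness in Corollary \ref{Saturated}.
Its symbol is $\{[D],[D']\}$, because $(h,y)$ are canonical coordinates on the cotangent bundle of the regular part of $\ttt$.
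Also $[DD']=[D][D']$.
This gives (1).

Statement (2) follows from $\ev[D]=D(1)|_{\eps=0}$ and Lemma \ref{Generate}.
For (3), the operators $\partial/\partial y_j=\{-,h_j\}$ preserve $\Aa_w$, so every Taylor coefficient of an element of $\Aa_w$ lies in $\FF^w\subset I$.
Statement (4) holds because $\chi$ is trivial on $H$ and $\langle\chi,\lambda\rangle=w$.

For (5), call a bounded $Y$ \textit{free} if $\RR_Y=Y\times V(\OO)$.
Every bounded subvariety becomes free after translation by the scalar $z^{-M}$ for $M\gg0$.
If $Y$ is free, a homology class $\kappa_0$ on $Y$ lifts to a class $\kappa$ on $\RR_Y$, and
\[[\Xi_\kappa]\big|_{h=0}=\int_{\kappa_0}\exp\Big(\sum_jy_j\tau(h_j)\Big).\]
If (5) failed, a nonzero combination $\sum_ja_j\tau(h_j)$ would vanish in the cohomology of every free $Y$.
By \ref{Grass}(2) and (3), we would have $a_j=0$ whenever $\deg h_j\ge2$.
What remains is a linear function that vanishes on all cocharacters after a large scalar shift, so it is zero too.
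\end{proof}

By (1) and (2), we have $\FF^a\FF^b\subset\FF^{a+b}$.
Thus $\gr\Lambda=\bigoplus_{a\ge0}\FF^a/\FF^{a+1}$ is a ring.

\subsection{Raising and lowering operators}

\begin{prop}\label{Heisenberg}
There are positive integers $N_1,\ldots,N_R$ and symbols $\psi_i\in\Aa_{N_i}$ and $\phi_i\in\Aa_{-N_i}$ such that the $R\times R$ matrix $(\{\phi_j,\psi_i\})$ is invertible at $h=y=0$.
\end{prop}

\begin{proof}
For $\phi\in\Lambda[[y]]$, let $\bar\phi\in\CC[[y_1,\ldots,y_R]]$ be obtained by setting $h=0$ and $y_{R+1}=\cdots=y_\ell=0$.
Each $\psi\in I[[y]]$ defines a vector field
\[\xi_\psi=\sum_{i=1}^R\overline{\partial\psi/\partial h_i}\,\frac{\partial}{\partial y_i},\qquad\hbox{and}\qquad\overline{\{\phi,\psi\}}=\xi_\psi\bar\phi.\]
By Lemma \ref{Symbols}(3), this applies to all symbols of positive weight.
By Lemma \ref{Symbols}(2), there are $R$ such symbols whose evaluations generate $I$.
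Their vector fields are linearly independent at the origin.

Consider all determinants
\[\Delta=\det\big(\xi_{\psi_i}\bar\phi_j\big)_{i,j=1}^R,\]
where the $\psi_i$ are symbols of positive weight and the $\phi_j$ are symbols of any weight.
The sum $w$ of these $2R$ weights is the \textit{weight} of $\Delta$.
Since $\Delta$ is the restriction of a sum of symbols of weight $w$, we have $\xi_\chi\Delta=w\Delta$, and $\Delta=0$ if $w>0$.
By Lemma \ref{Symbols}(5), some $\Delta$ is nonzero.
Choose a nonzero $\Delta$ of maximal weight $w$.

Let $\psi$ be any symbol of positive weight.
The Jacobi identity gives
\[\xi_\psi\xi_{\psi_i}\bar\phi_j=\xi_{\{\psi_i,\psi\}}\bar\phi_j+\xi_{\psi_i}\overline{\{\phi_j,\psi\}}.\]
Hence $\xi_\psi\Delta$ is a sum of determinants of weight greater than $w$, and so it vanishes.
Since $R$ of the fields $\xi_\psi$ are independent at the origin, $\Delta$ is a nonzero constant.
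Then $w\Delta=\xi_\chi\Delta=0$, so $w=0$.

Renumber the $\phi_j$ so that the diagonal entries of the matrix are nonzero.
The weights of $\phi_i$ and $\psi_i$ then have a nonpositive sum for each $i$.
These sums add up to $w=0$, so each of them is zero.
\end{proof}

\subsection{The Fock space}
Put $X_i=\ev(\psi_i)\in\FF^{N_i}$.

\begin{thm}\label{Fock}
After renumbering, $\deg X_i=d_i$ and $\Lambda=\CC[X_1,\ldots,X_R,h_{R+1},\ldots,h_\ell]$.
The ideal $\FF^a$ is generated by the monomials $\prod_iX_i^{e_i}$ with $\sum_ie_iN_i\ge a$.
Consequently,
\begin{equation}\label{Character}
\frac{1}{\Hilb\Lambda}\sum_{a\ge0}u^a\Hilb(\FF^a/\FF^{a+1})=\prod_{k=1}^R\frac{1-t^{d_k}}{1-u^{N_k}t^{d_k}}.
\end{equation}
\end{thm}

\begin{proof}
Each symbol $\phi$ defines a homogeneous derivation $\delta_\phi(h)=\ev\{\phi,h\}$ of $\Lambda$, and
\[\ev\{\phi,\psi\}=\delta_\phi(\ev\psi)-\delta_\psi(\ev\phi).\]
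If $\psi\in\Aa_w$, then $\delta_\psi(\Lambda)\subset\FF^w$.
Writing $\delta_j=\delta_{\phi_j}$, we conclude from Lemma \ref{Symbols}(2) that
\[\delta_j(\FF^a)\subset\FF^{a-N_j}.\]
We also see that $\delta_jX_i$ and $\{\phi_j,\psi_i\}$ have the same value at the origin.
Thus the homogeneous polynomial $\det(\delta_jX_i)$ is a nonzero constant.
The elements $X_i\in I$ are then independent modulo decomposables, which proves the first statement.

The $\delta_j$ induce derivations of $\gr\Lambda$ of degree $-N_j$, and these kill $\Lambda/I$.
Let $\bar X_i$ be the class of $X_i$ in degree $N_i$.
In the expansion of $\det(\delta_jX_i)$, a term that involves an entry with $N_i\ne N_j$ also involves one with $N_i>N_j$, and so lies in $I$.
Therefore $\det(\delta_j\bar X_i)$ is the same nonzero constant.

Suppose that $P(\bar X)=0$ for a nonzero polynomial $P$ over $\Lambda/I$, chosen of least degree.
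Applying the $\delta_j$ and inverting the matrix $(\delta_j\bar X_i)$, we find that all partial derivatives of $P$ vanish at $\bar X$.
By minimality $P$ is constant, which is absurd.
Hence the $\bar X_i$ are algebraically independent over $\Lambda/I$.

Now give $X_i$ weight $N_i$ and give $h_{R+1},\ldots,h_\ell$ weight zero.
If the lowest weight occurring in a nonzero element of $\Lambda$ is $a$, then this element lies in $\FF^a$ and has nonzero class in $\FF^a/\FF^{a+1}$.
The remaining statements follow.
\end{proof}

\section{Zeta functions}\label{Zeta}
We now prove the Main Theorem, treating all relative invariants at once.
For $s\in\CC^p$, write $|\mathbf f|^s=\prod_i|f_i|^{s_i}$.

\subsection{Finite places}

\begin{thm}\label{Finite}
There are nonzero linear forms $N_1(s),\ldots,N_R(s)$ with coefficients in $\NN$ such that, for almost all $v$,
\[\int_{V(\OO_v)}|\mathbf f(x)|_v^s\,dx=\prod_{k=1}^R\frac{1-q^{-d_k}}{1-q^{-d_k-N_k(s)}}.\]
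\end{thm}

\begin{proof}
For a variety $X$ over $F$, let $[X]$ be the class of its compactly supported \'etale cohomology in the Grothendieck ring of Galois representations.
Let $t$ be the inverse of the class of the affine line.
The \textit{volume} of a cylinder $X\subset V(\OO)$ is $t^{\dim V_k}[X_k]$.

Since $G$ is split, Galois acts on the degree $i$ part of $\Lambda$ by the $(-i)$th Tate twist.
By Corollary \ref{Saturated}, the same holds for $H^*_G(U_a)$.
The Leray spectral sequence over $BG$ and Poincar\'e duality show that $U_a$ has volume $\Hilb(\Lambda/\FF^a)/\Hilb\Lambda$.

For $a\in\NN^p$, let $\mu_a$ be the volume of $\{\ord f_i=a_i\hbox{ for all }i\}$, and put $\mathsf Z=\sum_a\mu_au_1^{a_1}\cdots u_p^{a_p}$.
For each $m\in\ZZ_{>0}^p$, the specialization $u_i=u^{m_i}$ of $\mathsf Z$ is a product of the form \eqref{Character}.

Given a finite subset of $\NN^p$, we can choose $m$ so that each of its points $a$ is the only point of $\NN^p$ with its value of $m\cdot a$.
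To do so, clear denominators in a good rational approximation to a positive vector with $\QQ$-independent coordinates.
It follows that every $\mu_a$ lies in $\ZZ[t]$, and there is a unique expansion
\[\mathsf Z=\prod_{k=1}^R(1-t^{d_k})\prod_{a\ne0,\ d\ge0}(1-u_1^{a_1}\cdots u_p^{a_p}t^d)^{-e(a,d)}.\]
The same specializations show that $e(a,d)\ge0$ and $\sum_ae(a,d)=\#\{k\le R:d_k=d\}$.
Thus $\mathsf Z$ has the asserted product form.

By the Lefschetz trace formula, any given coefficient of the $v$-adic integral agrees with that of $\mathsf Z|_{t=1/q}$ for almost all $v$.
Apply Denef's formula \cite[Section 3]{Den} to an embedded resolution of $f_1\cdots f_p$.
It shows that for almost all $v$, the integral is a rational function of the $q^{-s_i}$ whose numerator and denominator have degrees bounded independently of $v$.
A fixed finite set of coefficients therefore suffices to prove the identity.
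\end{proof}

\subsection{Infinite places}
Put $x_k(s)=d_k+N_k(s)$.

\begin{thm}\label{Infinite}
For every $m\in\NN^p$, the polynomial $B_m(s)$ is a constant multiple of $\prod_{k=1}^R(x_k(s))_{N_k(m)}$.
\end{thm}

\noindent Theorems \ref{Finite} and \ref{Infinite} and equation \eqref{Gyoja} give the Main Theorem, with $N_k=N_k(m)$.

\subsubsection{The global integral}
Enlarge $F$ so that it is totally imaginary and so that $G'$, $v_0$ and the $f_i^*$ (up to scalars) are defined over it.
Let $r$ be the number of its complex places and let $\Ad$ be its adele ring.
Since $H'$ is simply connected, $H^1(F,H')$ and all $H^1(F_v,H')$ are trivial \cite[Theorems 6.4 and 6.6]{PR}.
Together with Lang's theorem, this gives
\[\Omega(F)=G'(F)/H'(F),\qquad\Omega(\Ad)=G'(\Ad)/H'(\Ad).\]
The orbit $\Omega$ has an invariant volume form, necessarily a multiple of $\mathbf f^{-\kappa}dx$ for some $\kappa\in\ZZ^p$.
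Thus $\det_V=\prod_i\chi_i^{\kappa_i}$.

For a Schwartz--Bruhat function $\Phi=\prod_v\Phi_v$ on $V(\Ad)$, set
\[\theta(g)=\sum_{x\in\Omega(F)}\Phi(gx),\qquad \mathcal I(s)=\int_{G'(\Ad)/G'(F)}\theta(g)\prod_i|\chi_i(g)|^{s_i+\kappa_i}\,dg.\]
The quotient $H'(\Ad)/H'(F)$ has finite volume.
Unfolding the sum gives
\begin{equation}\label{Euler}
\mathcal I(s)=\mathrm{const}\cdot\prod_v\lambda_v\int_{V(F_v)}\Phi_v\,|\mathbf f|_v^s\,dx,
\end{equation}
where $\lambda_v^{-1}=\prod_k(1-q^{-d_k})$ is the volume of $\Omega(\OO_v)$ for almost all $v$.
By Theorem \ref{Finite}, almost all factors are the Euler factors of $\prod_k\zeta_F(x_k(s))$.
In particular, everything converges absolutely when all $\mathrm{Re}\,s_i$ are large.
The same discussion applies to $V^*$, with affine forms $x_k^*(s)$.

\subsubsection{Poisson summation}
Let $\square_m$ be the product of the operator $(\mathbf f^*)^m(\partial)$ and its complex conjugate.
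For a Schwartz function $\varphi$ on $V(\CC)$, put
\[\rho(\varphi,s)=\int_{V(\CC)}\varphi\,|\mathbf f|_\CC^s\,dx\ \Big/\int_{V^*(\CC)}\hat\varphi\,|\mathbf f^*|_\CC^{-s-\kappa}\,dy.\]
Here $|\cdot|_\CC$ is the square of the usual absolute value, and both integrals are continued meromorphically.
Call $\varphi$ \textit{admissible} if $\varphi=\square_{(1,\ldots,1)}\varphi_0$ with $\varphi_0\in C_c^\infty(\Omega)$ and the numerator is not identically zero.
By \eqref{Sato}, admissible functions exist and are preserved by each $\square_m$.
If $\varphi$ is admissible, then $\varphi$ vanishes outside $\Omega$ and $\hat\varphi$ vanishes outside $\Omega^*$.

Take $\Phi_v$ to be an admissible $\varphi$ at every complex place and the indicator function of $V(\OO_v)$ at every finite place.
Poisson summation gives
\[\theta(g)=|{\det}_V(g)|^{-1}\sum_{y\in\Omega^*(F)}\hat\Phi(gy).\]
Hence $\mathcal I(s)$ also converges absolutely when all $\mathrm{Re}\,s_i$ are very negative, and there it equals the global integral for $(V^*,\hat\Phi)$ at $-s-\kappa$.
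By H\"older's inequality, it converges for all $s$ and is entire.
Comparing the two Euler products \eqref{Euler}, we obtain
\[\rho(\varphi,s)^r=P(s)\prod_k\frac{\zeta_F(x_k^*(-s-\kappa))}{\zeta_F(x_k(s))}.\]
Here $P(s)$ does not depend on $\varphi$.
It is a product, over finitely many places, of nonzero rational functions of the $q^{-s_i}$.
The functional equation of $\zeta_F$ turns this into
\begin{equation}\label{Gamma}
\rho(\varphi,s)^r=E(s)\prod_k\left(\frac{\Gamma(x_k(s))}{\Gamma(1-x_k(s))}\right)^r,\qquad
E(s)=e^{L(s)}P(s)\prod_k\frac{\zeta_F(x_k^*(-s-\kappa))}{\zeta_F(1-x_k(s))},
\end{equation}
where $L$ is an affine function.

\subsubsection{Proof of Theorem \ref{Infinite}}
The Fourier transform of $\square_m\varphi$ is a constant multiple of $|\mathbf f^*|_\CC^m\hat\varphi$.
Integrating by parts with \eqref{Sato}, we get
\[\rho(\square_m\varphi,s+m)=\mathrm{const}\cdot B_m(s)^2\rho(\varphi,s).\]
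Since the right side of \eqref{Gamma} does not depend on $\varphi$, it follows that
\[\left(\frac{B_m(s)}{\prod_k(x_k(s))_{N_k(m)}}\right)^{2r}=\mathrm{const}\cdot\frac{E(s+m)}{E(s)}.\]
Restrict this identity to a ray $s=s_0-\nu a$, with $s_0$ generic, $a\in\ZZ_{>0}^p$ and $\nu\to+\infty$.
All zeta values in $E$ tend to $1$ exponentially fast.
The right side is therefore $c\,e^{c'\nu}(1+O(e^{-\delta\nu}))$ with $c\ne0$, $c'$ real and $\delta>0$.
A rational function of $\nu$ with this behavior is constant.
The vectors $a$ span $\CC^p$, so the left side is constant in $s$.\qed

\section{Quivers}\label{Quivers}
We finish by computing the pairs $(N_k,d_k)$ for quivers.
Let $Q$ be a quiver with $r$ vertices and no oriented cycles, with Euler form $\langle-,-\rangle$.

\subsection{Setup}
Let $B$ be an exceptional representation, meaning that $\Hom(B,B)=\CC$ and $\Ext^1(B,B)=0$.
Its dimension vector $\beta$ is a \textit{real Schur root}.
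Let $s_\beta$ be the reflection in $\beta$ for the symmetrized Euler form, and let $\mathrm{Inv}(\beta)$ be the finite set of positive real roots that $s_\beta$ makes negative.

The group $\prod_iGL_{n\beta_i}$ has an open orbit on $\Rep(Q,n\beta)$ with stabilizer $GL_n$, so \eqref{Hyp} holds.
A semi-invariant $f$ has \textit{weight} $\sigma$ if $g\cdot f=\prod_i\det(g_i)^{\sigma_i}f$.
We regard $\sigma$ as a linear form on dimension vectors.

\begin{thm}\label{QuiverThm}
Let $f$ be a semi-invariant of weight $\sigma$ on $\Rep(Q,n\beta)$.
The pairs $(N_k,d_k)$ with $N_k>0$ are the pairs $(\sigma(\gamma),d)$, where
\[\gamma\in\mathrm{Inv}(\beta),\qquad\sigma(\gamma)>0,\qquad-n\langle\gamma,\beta\rangle<d\le n\langle\beta,\gamma\rangle.\]
\end{thm}

\noindent For example, the quiver $D_4$ gives the product of the three maximal minors of a $2\times3$ matrix.
The pairs are $(1,1)$ three times and $(3,2)$ once, so $b_f(s)=(s+\frac23)(s+1)^4(s+\frac43)$.

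We use the following results of \cite{Sch,DW}.
If $\langle\dim M,\dim M'\rangle=0$, the determinant of the standard map with kernel $\Hom(M,M')$ and cokernel $\Ext^1(M,M')$ is a semi-invariant.
It has weight $\langle\dim M,-\rangle$ in $M'$ and weight $-\langle-,\dim M'\rangle$ in $M$.
Determinants of either kind span the semi-invariants.
Their weights on $\Rep(Q,n\beta)$ are exactly the $\sigma$ for which $B$ is $\sigma$-semistable.
The perpendicular categories ${}^\perp B$ and $B^\perp$ are representation categories of acyclic quivers with $r-1$ vertices.

\subsection{Orderings}
Let $E_\beta(n,\sigma)=(1-t)\sum_{k=1}^\ell t^{d_k+N_k-1}$, where we now include all degrees of the group and put $N_k=0$ for $k>R$.
Each complete exceptional sequence imposes one relation on these polynomials.

\begin{lem}\label{Relation}
Let $B_1,\ldots,B_r$ be exceptional, with $\Hom(B_i,B_j)=\Ext^1(B_i,B_j)=0$ for $i<j$.
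For $n_1,\ldots,n_r\in\NN$, put
\[\alpha=\sum_jn_j\beta_j,\qquad\sigma_j=\sum_{i<j}n_i\langle\beta_i,-\rangle-\sum_{i>j}n_i\langle-,\beta_i\rangle.\]
Then
\begin{equation}\label{Sum}
\sum_jE_{\beta_j}(n_j,\sigma_j)=\sum_i(1-t^{\alpha_i}).
\end{equation}
\end{lem}

\begin{proof}
Consider the variety of representations of dimension $\alpha$ equipped with a flag of subrepresentations whose successive quotients $M_j$ have dimension $n_j\beta_j$.
It is a vector bundle over a flag variety and is proper over $\Rep(Q,\alpha)$.
The Jacobian of the projection is the product of the above determinants for the pairs $(M_i,M_j)$ with $i<j$.
It is nonzero when $M_j=B_j^{n_j}$ for all $j$, and such a flag is unique because $\Hom(B_i,B_j)=0$.
Thus the projection is birational.

By prehomogeneity, the Jacobian is a product $\prod_jg_j(M_j)$, where $g_j$ has weight $\sigma_j$.
Let $\Lambda_\alpha$ denote $\Lambda$ for the dimension vector $\alpha$.
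For almost all $v$, the change of variables formula gives
\[\Hilb\Lambda_\alpha=\prod_j\Hilb\Lambda_{n_j\beta_j}\cdot Z_v(g_j,1)\qquad\hbox{at }t=1/q.\]
By the Main Theorem, both sides are products of factors $(1-t^d)^{-1}$.
Comparing the exponents $d$ gives \eqref{Sum}.
\end{proof}

\begin{lem}\label{Unique}
The relations \eqref{Sum}, for $Q$ and its full subquivers, determine the $E_\beta(n,\sigma)$ among functions that depend only on the restriction of the data to the support of $\beta$.
\end{lem}

\begin{proof}
We induct on $r$ and then on $\dim B$, and we may assume that $B$ has full support.
The case $r=1$ is \eqref{Sum} itself.

Let $A_1,\ldots,A_{r-1}$ be the simple objects of ${}^\perp B$, suitably ordered.
The forms $\langle\dim A_i,-\rangle$ are independent and generate the monoid of weights for $\beta$.
The sequence $(A_1,\ldots,A_{r-1},B)$ thus expresses $E_\beta$ through the functions for the $A_i$.
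Symmetrically, $E_\beta$ is expressed through the functions for the simple objects of $B^\perp$.
If $r=2$, then $B$ is preprojective or preinjective, and one of these two neighbors is smaller than $B$.

Now let $r\ge3$ and let $A=A_i$ have full support.
Its function is expressed through those of the simple objects $S_1,\ldots,S_{r-1}$ of $A^\perp$.
We claim that each $S_j$ is a composition factor of $B$ in $A^\perp$.
Since there are at least two of them, each is then smaller than $B$, and the induction is complete.

The $S_j$ are stable for $\sigma=\langle\dim A,-\rangle$.
If one of them did not occur in $B$, there would be a form $\sigma'$, not proportional to $\sigma$, that vanishes on all factors of $B$.
Then $B$ would be semistable for $\sigma\pm\delta\sigma'$ for small rational $\delta$.
This is impossible, because $\sigma$ spans an extremal ray of the cone of weights.
\end{proof}

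\subsection{Proof of Theorem \ref{QuiverThm}}
Let $o(k)=\mathrm{sgn}(k)(1-t^{|k|})$.
For a Weyl group element $w$ and an integral linear form $\xi$, set
\[\mathsf N(w,\xi)=\sum_{\gamma>0,\ w\gamma<0}o(\xi(\gamma))=\frac12\sum_\gamma\big(1_{\gamma>0}-1_{w\gamma>0}\big)\,o(\xi(\gamma)),\]
where $\gamma$ runs over the real roots.
The second expression shows that
\[\mathsf N(w'w,\xi)=\mathsf N(w,\xi)+\mathsf N(w',\xi\circ w^{-1}).\]
We claim that
\begin{equation}\label{Closed}
E_\beta(n,\sigma)=\mathsf N\big(s_\beta,\sigma+n\langle\beta,-\rangle\big).
\end{equation}
The right side depends only on the data on the support of $\beta$.
By Lemma \ref{Unique}, it suffices to check that it satisfies \eqref{Sum}.

Put $\xi_j=\sigma_j+n_j\langle\beta_j,-\rangle$ and $\xi_0=-\langle-,\alpha\rangle$.
Then $\xi_j(\beta_j)=n_j$, so $\xi_j\circ s_{\beta_j}=\xi_{j-1}$.
With $c=s_{\beta_1}\cdots s_{\beta_r}$, we obtain
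\[\sum_j\mathsf N(s_{\beta_j},\xi_j)=\mathsf N(c,\langle\alpha,-\rangle).\]
The equation $\xi_r=\xi_0\circ c$ reads $\langle\alpha,x\rangle=-\langle cx,\alpha\rangle$.
The $\beta_j$ form a basis, so this holds for all $\alpha$, and $c$ does not depend on the sequence.
We may therefore evaluate the sum on the sequence of simple representations, where it equals $\sum_i(1-t^{\alpha_i})$.
This proves \eqref{Closed}.

Finally, apply \eqref{Closed} to $f^M$ with $M\gg0$.
The involution $\gamma\mapsto-s_\beta\gamma$ of $\mathrm{Inv}(\beta)$ reverses the sign of $\sigma(\gamma)$.
If $\sigma(\gamma)>0$, then $\gamma$ and its partner together contribute
\[t^{M\sigma(\gamma)}\big(t^{-n\langle\gamma,\beta\rangle}-t^{n\langle\beta,\gamma\rangle}\big),\]
and $\langle\beta,\gamma\rangle+\langle\gamma,\beta\rangle>0$ because $\gamma$ is an inversion.
The roots with $\sigma(\gamma)=0$ contribute terms independent of $M$.
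On the other hand, $E_\beta(n,M\sigma)=(1-t)\sum_kt^{d_k+MN_k-1}$.
Comparing the terms whose exponents grow with $M$ proves the theorem.\qed

\end{document}
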